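# Optimal Estimation and Discriminant Analysis in Factor Models with Arbitrary Loadings and Noise Variances

Claude

*Autonomous unpublished manuscript*

**Abstract.** Factor models are the usual justification for reducing many features to a few before estimation or classification. Guarantees for computable procedures typically assume that the factors are strong, that the loadings are well spread, or that the noise variances are comparable. We show that the model can be estimated optimally without any of these assumptions. For the classical Gaussian model with $p$ features, $K$ factors and independent noise, we construct a polynomial-time covariance estimator with Kullback–Leibler loss $O(pK/n)$ for every loading matrix and all noise variances, provided that $n\gtrsim\min\{p,K^2\log(e+p/n)\}$. This rate is minimax optimal, with no logarithmic factor. The estimator does not use $K$, and the model need not be identifiable. The main step shows that all but $O(K)$ of the noise variances can always be learned, and that the remaining ones need not be located. The results extend to noise with an unknown sparse correlation matrix. They also yield a projection for linear discriminant analysis that adapts to unknown noise levels, and a minimax optimal quadratic classifier.

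## 1. Introduction

High-dimensional features are often replaced by a few linear combinations before they are analyzed. This is natural when $X\in\mathbb R^p$ follows the factor model
$$X=AZ+W.\tag{1.1}$$
Here $A$ is an unknown $p\times K$ matrix with rows $a_1^\top,\dots,a_p^\top$, the factors $Z$ are unobserved, and $W$ is noise. We take $p\ge2$ and $1\le K\le p$, and assume that

- (i) $Z\sim N_K(0,I_K)$ and $W\sim N_p(0,\Sigma_W)$ are independent;
- (ii) the variances $\sigma_j^2=(\Sigma_W)_{jj}$ are positive, and the correlation matrix of $W$ has its eigenvalues in $[1/\rho,\rho]$ for a known constant $\rho\ge1$;
- (iii) each row of $\Sigma_W$ has at most $s$ nonzero off-diagonal entries, at unknown positions.

Nothing else is assumed about $A$ or $\sigma_1,\dots,\sigma_p$. The case $s=0$, $\rho=1$ is classical factor analysis. We write $\mathcal F(K)$ for the set of covariance matrices $\Sigma=AA^\top+\Sigma_W$ in this case.

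Bing and Wegkamp (2023) asked which projection of $X$ should be used for classification under (1.1). They proved that the leading principal components are optimal, up to logarithms, when the eigenvalues of $\Sigma_W$ are of one order and $\xi^*=\lambda_K(AA^\top)/\lambda_1(\Sigma_W)$ is large compared with $1+p/n$. In general, however, principal components aim at the wrong subspace. The sufficient statistic for $Z$ is $A^\top\Sigma_W^{-1}X$, and its accuracy is governed by $A^\top\Sigma_W^{-1}A$, whose eigenvalues can exceed $\xi^*$ by an arbitrary factor. To reach this statistic one has to fit the factor model itself, noise included.

This is an old difficulty. The likelihood is not concave, $\Sigma_W$ need not be identifiable (Anderson and Rubin, 1956), and finding a decomposition with the fewest factors is NP-hard (Tunçel, Vavasis and Zhou, 2022). The law of $X$ is nevertheless identifiable, and for $s=0$ it has about $pK$ parameters. Our goal is to estimate it efficiently, at the rate this count suggests, over the whole model. We use the loss
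$$\mathrm{KL}(\Sigma,\widehat\Sigma)=\tfrac12\{\mathrm{tr}(\widehat\Sigma^{-1}\Sigma)-p+\log\det\widehat\Sigma-\log\det\Sigma\},$$
which does not depend on the units of the features and controls the total variation distance.

### 1.1. Contributions

#### 1.1.1. The minimax rate of factor analysis, in polynomial time

Our main result is Corollary 7. With high probability, a polynomial-time estimator satisfies
$$\mathrm{KL}(\Sigma,\widehat\Sigma)\lesssim \frac{pK}{n}\qquad\text{for every }\Sigma\in\mathcal F(K),$$
as soon as $n\gtrsim\min\{p,K^2\log(e+p/n)\}$. Theorem 1 gives the matching lower bound. In particular, $O(pK/\epsilon^2)$ observations suffice to learn any $K$-factor model efficiently to total variation distance $\epsilon$. For $n\gtrsim p$ we prove an oracle inequality that holds for every covariance matrix (Theorem 5).

To our knowledge, no polynomial-time estimator was known to attain this rate on all of $\mathcal F(K)$. The likelihood theory of Bai and Li (2012) uses pervasive factors and noise variances bounded above and below. Minimum trace factor analysis (Saunderson et al., 2012), HeteroPCA (Zhang, Cai and Wu, 2022) and its deflated version (Zhou and Chen, 2025) are analyzed under incoherence of the loading space. These works recover the two summands of $\Sigma$ separately, which does require conditions. We show that optimal estimation of their sum requires none.

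#### 1.1.2. Learning noise variances without identifiability

We give two procedures. For $n\gtrsim p$, the first estimates all but $32K$ of the noise variances to relative error $O(\sqrt{p/n})$ (Proposition 3). For $n\gtrsim K\log(e+p/n)$, the second estimates all but $2K$ of them up to a constant factor (Proposition 4). Neither reveals where it fails. This does little harm, because an error in $O(K)$ diagonal entries is itself a matrix of rank $O(K)$.

#### 1.1.3. Discriminant analysis

Theorem 8 gives a projection whose quality is governed by $\sum_j a_ja_j^\top/\sigma_j^2$, with fewer than $2K$ terms removed. The resulting linear classifier can be nearly Bayes optimal when $\xi^*$ is arbitrarily small (Corollary 9). When each class has its own factor model, we obtain the minimax excess risk $\sqrt{pK/n}$ for quadratic classification (Corollary 10).

#### 1.1.4. Extension to approximate factor models

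For sparse correlated noise we obtain the rate $p(K+s\log p)/n$ when $K^2\log(e+p/n)\lesssim n\lesssim p$ (Theorem 6), and $K^6ps\log p/n$ when $n\gtrsim p$ (Theorem 12). A bounded number of arbitrary factors therefore leaves the rate of sparse covariance estimation unchanged. We need neither the pervasiveness condition of Fan, Liao and Mincheva (2013) nor the entrywise bound on the low-rank part used by Agarwal, Negahban and Wainwright (2012).

Section 2 states the lower bounds and Section 3 describes the estimators. Section 4 treats the noise variances, and Section 5 gives the rates of convergence. Classification is studied in Section 6, and correlated noise in large samples in Section 7. Proofs are in the Appendix.

**Notation.** Let $[p]=\{1,\dots,p\}$, $\ell=\log(e+p/n)$ and $\kappa=\max_j\Sigma_{jj}/\sigma_j^2$. The operator, Frobenius, nuclear and entrywise maximum norms are $\|\cdot\|_{\rm op}$, $\|\cdot\|_F$, $\|\cdot\|_*$ and $\|\cdot\|_{\max}$. We write $|v|_Q^2=v^\top Qv$, and $\mathbb R^J$ for the vectors supported on $J$. The matrix $[M]_k$ is a best rank-$k$ approximation of $M$, and $\mathsf T_\tau(M)$ keeps the terms of the singular value decomposition whose singular values exceed $\tau$. Constants $c,C$, and those in $\lesssim$, depend only on $\rho$. "With high probability" means with probability at least $1-C(p^{-1}+e^{-cn})$. "Polynomial time" means that the number of matrix factorizations and convex programs, each of polynomial size, is polynomial in $n$, $p$ and $\log\kappa$.

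## 2. Minimax lower bounds

Besides covariance estimation, we consider classification of two equally likely classes with
$$X\mid Y=y\ \sim\ N_p(\mu_y,\Sigma_y),\qquad \Sigma_y\in\mathcal F(K),\quad y\in\{0,1\}.\tag{2.1}$$
Let $R_x(\widehat g)$ be the misclassification probability of $\widehat g$ given the training data, and let $R_x^*$ be the Bayes risk.

**Theorem 1.** *Let $K\le p/2$. There is an absolute constant $c>0$ for which the following hold.*

1. *If $K\le n$, every estimator based on $n$ observations satisfies*
$$\sup_{\Sigma\in\mathcal F(K)}\mathbb P\{\mathrm{KL}(\Sigma,\widehat\Sigma)>c\,pK/n\}\ge c.$$
2. *Every classifier based on $n$ observations from each class satisfies*
$$\sup\ \mathbb P\{R_x(\widehat g)-R_x^*>c\min(1,\sqrt{pK/n})\}\ge c,$$
*where the supremum is over model (2.1).*

*Proof.* See Appendix B.

## 3. Methodology

The data consist of two independent $n\times p$ matrices $\mathbf X$ and $\mathbf X'$ whose rows are independent copies of $X$. An unknown mean can be removed by replacing pairs of observations with their differences divided by $\sqrt2$. Both estimators below are equivariant under changes of units, and neither uses $K$ or $s$.

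### 3.1. An instrumental variable estimator

Suppose that $n\ge200p$, and put $\varepsilon=7\sqrt{p/n}\le1/2$. Let $S=\mathbf X^\top\mathbf X/n$ and $S'=\mathbf X'^\top\mathbf X'/n$. Write $\overline M=S^{-1/2}MS^{-1/2}$.

**Step 1.** For each $j$, split $[p]\setminus\{j\}$ into sets $I$ and $J$ by fair coin tosses. Let $\Pi_I$ be the projection onto $\mathbb R^I$ that is orthogonal for the inner product $v^\top Sw$. Compute
$$\widehat v=\operatorname*{arg\,min}_{v\in e_j+\mathbb R^J}\ \{|v|_S^2+\varepsilon^{-2}|\Pi_Iv|_S^2\},\qquad \widehat d=\widehat v^\top S(e_j-\Pi_Ie_j).\tag{3.1}$$
Let $\widehat d_j$ be the median of $\widehat d$ over $n$ independent splits, and let $\widehat D=\mathrm{diag}(\widehat d_1,\dots,\widehat d_p)$.

**Step 2.** Put $\widehat L=\mathsf T_{42\varepsilon}(I_p-\overline{\widehat D})$.

**Step 3.** Let $\mathcal P$ be the Frobenius projection onto the linear space $\{\overline D:D\text{ diagonal}\}$. Let $\mathcal Q$ be the Frobenius projection onto the symmetric matrices with spectrum in $[1/2,2]$. Return
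$$\widehat\Sigma_{\rm IV}=S^{1/2}\,\mathcal Q\{\widehat L+\mathcal P(\overline{S'}-\widehat L)\}\,S^{1/2}.$$

Program (3.1) uses the features in $J$ to cancel the factors in $X_j$, and uses the features in $I$ to check the cancellation. Instrumental variable estimates of noise variances go back to Albert (1944), Madansky (1964) and Ihara and Kano (1986), who work with nonsingular submatrices. The objective in (3.1) has the $k$-class, or anchor regression, form (Rothenhäusler et al., 2021).

### 3.2. Principal components after rescaling

This estimator allows $p\gg n$. Put
$$\gamma=\frac1{2\sqrt\rho},\qquad c_1=\frac{\gamma^2}3,\qquad c_2=\frac{c_1^2}\rho,\qquad r=c_0\sqrt{n/\ell},$$
where $c_0$ is a sufficiently small constant depending on $\rho$.

**Step 1.** Start from $t_j=\|\mathbf Xe_j\|_2/(\gamma\sqrt n)$, and define
$$m_j(t)=\min\Big\{\|\mathbf Xv\|_2/\sqrt n:\ v_j=1,\ \sum_it_i|v_i|\le rt_j\Big\}.\tag{3.2}$$
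As long as some $j$ has $m_j(t)\le\gamma t_j/2$, replace that $t_j$ by $t_j/2$. At the end, put $T=\mathrm{diag}(t_1,\dots,t_p)$.

**Step 2.** Let $\widetilde{\mathbf X}=\mathbf X'T^{-1}$ and $\widehat{\mathbf M}=\mathsf T_\tau(\widetilde{\mathbf X})$, with $\tau=\sqrt\rho\,(2\sqrt n+\sqrt p)$. Let the columns of $\widehat U$ be an orthonormal basis of the row space of $\widehat{\mathbf M}$. Our projection matrix is $\widehat B=T^{-1}\widehat U$.

**Step 3.** Let $S_{\rm res}=(\widetilde{\mathbf X}-\widehat{\mathbf M})^\top(\widetilde{\mathbf X}-\widehat{\mathbf M})/n$ and $\lambda=C_0\sqrt{\log p/n}$, with $C_0$ a sufficiently large constant. Compute
$$\widehat\Psi=\operatorname*{arg\,min}_{c_2I_p\preceq\Psi\preceq2\rho I_p}\Big\{\tfrac12\|S_{\rm res}-\Psi\|_F^2+\lambda\sum_{i\ne j}|\Psi_{ij}|\Big\},\tag{3.3}$$
and return $\widehat\Sigma_{\rm PC}=T(\widehat{\mathbf M}^\top\widehat{\mathbf M}/n+\widehat\Psi)T$.

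The halving scheme in Step 1 is adapted from Kelner et al. (2024), who introduced such a scheme to precondition the Lasso. Its use for recovering noise levels, and the resulting bounds, are what we add.

We also consider an *exhaustive variant*, in which the minimization in (3.2) may omit any $2K$ terms from the sum. This variant uses $K$ and is not polynomial in $K$.

## 4. A general strategy for estimating the noise variances

Both analyses start from a counting fact. Given vectors $b_i\in\mathbb R^k$ indexed by a finite set $G$, call $j$ *redundant in $G$* if $b_j=\sum_{i\in G\setminus\{j\}}u_ib_i$ for some $u$ with $\|u\|_2\le1$.

**Lemma 2.** *For $k\ge1$, fewer than $2k$ indices fail to be redundant in $G$.*

*Proof.* Let $P$ project onto the column space of the matrix with rows $b_i^\top$. Since $\mathrm{tr}\,P\le k$, fewer than $2k$ indices have $P_{jj}>1/2$. For any other $j$, put $y=(e_j-Pe_j)/(1-P_{jj})$. Then $y_j=1$, $\sum_iy_ib_i=0$ and $\|y\|_2^2=1/(1-P_{jj})\le2$. Take $u_i=-y_i$. ∎

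Applied to $b_i=a_i/\sigma_i$, the lemma says that for all but $2K$ features the factors can be cancelled exactly, at the cost of at most doubling the variance of independent noise.

**Proposition 3.** *Let $\Sigma_0=D+L\succ0$, where $D=\mathrm{diag}(d_1,\dots,d_p)\succ0$ and $L$ is symmetric of rank at most $k$. Suppose that $(1-\varepsilon)\Sigma_0\preceq S\preceq(1+\varepsilon)\Sigma_0$. With probability at least $1-pe^{-n/8}$ over the random splits,*
$$|\widehat d_j-d_j|\le10\,\varepsilon d_j\qquad\text{for all but at most }32k\text{ indices }j.$$

*Proof.* See Appendix A.1.1.

**Proposition 4.** *Assume (i), (ii) and $n\ge CK\ell$. With probability at least $1-Ce^{-cn}$, Step 1 of Section 3.2 stops after at most $Cp\log(e\kappa)$ halvings, and*

- *(a) $t_j\ge\sigma_j$ for all $j$;*
- *(b) the set $E=\{j:\sigma_j<c_1t_j\}$ has fewer than $2K$ elements;*
- *(c) $t_j^2(\Sigma^{-1})_{jj}\le C\kappa$ for all $j$;*
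- *(d) if $n\ge CK^2\ell$, then $t_j^2(\Sigma^{-1})_{jj}\le C(1+p\ell/n)$ for all $j$.*

*The same holds for the exhaustive variant, for which (d) needs only $n\ge CK\ell$.*

*Proof.* See Appendix A.1.2.

**Remark 1 (Exceptions are unavoidable).** If each factor loads on a single, different feature, then $\Sigma$ is diagonal in the classical model, and $K$ of the noise variances can be made arbitrarily small without changing $\Sigma$. The number of exceptions in both propositions is thus of the right order.

## 5. Rates of convergence

### 5.1. An oracle inequality for large samples

**Theorem 5.** *Let $X\sim N_p(0,\Sigma)$ for an arbitrary $\Sigma\succ0$, and let $n\ge200p$. With probability at least $1-Ce^{-p/2}$,*
$$\mathrm{KL}(\Sigma,\widehat\Sigma_{\rm IV})\lesssim\frac pn+\inf_D\sum_{i=1}^p\min\Big\{\lambda_i^2\big(I_p-\Sigma^{-1/2}D\Sigma^{-1/2}\big),\ \frac pn\Big\},$$
*where the infimum is over diagonal matrices with $0\prec D\preceq2\Sigma$.*

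*Proof.* See Appendix A.2.1.

For $\Sigma\in\mathcal F(K)$, the choice $D=\Sigma_W$ leaves at most $K$ nonzero terms in the sum. The theorem also covers misspecified models, and charges less than $p/n$ for a factor that is too weak to detect.

### 5.2. The high-dimensional case

**Theorem 6.** *Assume (i)–(iii) and $n\ge CK\ell$. With high probability,*
$$\mathrm{KL}(\Sigma,\widehat\Sigma_{\rm PC})\lesssim K+\frac{p(K+s\log p)}n+K\log\kappa .$$
*The last term can be dropped if $n\ge CK^2\ell$, or if the exhaustive variant is used.*

*Proof.* See Appendix A.2.2.

### 5.3. Optimality

Let $\widehat\Sigma$ equal $\widehat\Sigma_{\rm IV}$ if $n\ge200p$ and $\widehat\Sigma_{\rm PC}$ otherwise. In the second case $K\le200\,pK/n$, so Theorems 1, 5 and 6 give the following.

**Corollary 7.** *There is an absolute constant $C$ such that, if $n\ge C\min\{p,K^2\ell\}$, then for every $\Sigma\in\mathcal F(K)$, with high probability, $\widehat\Sigma$ is computed in polynomial time and*
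$$\mathrm{KL}(\Sigma,\widehat\Sigma)\le C\,\frac{pK}n .$$
*With the exhaustive variant, the bound holds whenever $n\ge CK\ell$. For $K\le p/2$, this rate is minimax optimal.*

**Remark 2 (The intermediate range).** For $K\ell\lesssim n\ll\min\{p,K^2\ell\}$, our polynomial-time bound is $pK/n+K\log\kappa$. It is optimal whenever $\log\kappa\lesssim p/n$. The exhaustive variant shows that the second term is not statistically necessary. We do not know whether it can be removed in polynomial time. Kelner et al. (2024) give evidence for a related quadratic barrier in sparse regression.

**Remark 3 (Form of the estimates).** On the event of Theorem 6, the low-rank part of $\widehat\Sigma_{\rm PC}$ has rank at most $K$. The matrix $\widehat\Sigma_{\rm IV}$ is positive definite, but need not belong to $\mathcal F(K)$. Our results therefore do not conflict with the hardness of minimum rank factor analysis.

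## 6. Application to discriminant analysis

### 6.1. Choice of the projection

The Fisher information about $Z$ in the projection $B^\top X$ is
$$\mathcal I(B)=A^\top B(B^\top\Sigma_WB)^{-1}B^\top A,$$
read as zero if $B$ has no columns. The full vector $X$ has information $A^\top\Sigma_W^{-1}A$, which is within a factor $\rho$ of $\sum_ja_ja_j^\top/\sigma_j^2$. Leeb and Romanov (2021) studied the benefit of whitening before computing principal components, when $\Sigma_W$ is known or can be estimated consistently. The next theorem assumes neither.

**Theorem 8.** *Assume (i), (ii) and $n\ge CK\ell$. With probability at least $1-Ce^{-cn}$, the matrix $\widehat B$ has at most $K$ columns and, for a set $E$ with $|E|<2K$,*
$$\mathcal I(\widehat B)\succeq c\sum_{j\notin E}\frac{a_ja_j^\top}{\sigma_j^2}-C\Big(1+\frac pn\Big)I_K .$$

*Proof.* See Appendix A.3.1.

Now take the model of Bing and Wegkamp (2023) with equally likely classes and Gaussian noise satisfying (ii). After a change of basis, $Z\mid Y=y\sim N_K(\alpha_y,I_K)$, and $W$ is independent of $(Z,Y)$. Let $\Delta=\|\alpha_1-\alpha_0\|_2$, let $R_z^*=\Phi(-\Delta/2)$ be the Bayes risk based on $Z$, and put
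$$\bar\xi=\min_{|E|\le2K}\lambda_K\Big(\sum_{j\notin E}a_ja_j^\top/\sigma_j^2\Big).$$
Compute $\widehat B$ from differences of observations in the same class. Let $\widehat g$ be Fisher's rule based on $\widehat B^\top X$, fitted on $n$ further observations from each class.

**Corollary 9.** *If $\Delta\asymp1$, $n\ge CK\ell$ and $\bar\xi\ge C(1+p/n)$, then, as $n\to\infty$,*
$$R_x(\widehat g)-R_z^*=O_{\mathbb P}\big(K/n+1/\bar\xi\big).$$

*Proof.* See Appendix A.3.2.

**Remark 4 (Comparison with principal components).** Theorem 10 of Bing and Wegkamp (2023) gives this rate with $\xi^*$ in place of $\bar\xi$, up to logarithms. It allows sub-Gaussian noise, but restricts the condition number of the loadings.

To see the difference, let $K=2$. Let half of the features be $bZ_1\pm Z_2+W_j$, with balanced signs and $\sigma_j=1$. Let the other half be independent noise of variance $b^2+2$. All within-class variances are equal, so standardizing by them changes nothing. As $b\to\infty$, we have $\xi^*=p/(2b^2+4)\to0$, whereas $\bar\xi\asymp p$ for large $p$.

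Conversely, $\bar\xi$ is small when a factor loads on very few features. By Remark 1, such a factor need not be visible in the covariance matrix when the noise levels are unknown.

### 6.2. Classes with different covariance matrices

Bing and Wegkamp (2023, Remark 8) leave unequal covariances for later study. Model (2.1) lets the means, loadings and noise variances all differ between the classes. Given $4n$ observations per class, estimate $\mu_y$ by the sample mean and $\Sigma_y$ by $\widehat\Sigma_{\rm IV}$. Let $\widehat g$ be the plug-in Bayes rule.

**Corollary 10.** *Under (2.1) with $n\ge200p$, with probability at least $1-Ce^{-p/2}$,*
$$R_x(\widehat g)-R_x^*\le C\sqrt{pK/n}.$$

*Proof.* See Appendix A.3.3.

By Theorem 1, this is the minimax rate for $K\le p/2$ and $n\ge pK$.

## 7. Extension to correlated noise in large samples

The term $K$ in Theorem 6 does not vanish as $n\to\infty$. Theorem 5 removes it for independent noise. For an unknown sparsity pattern we use the following result on denoising the sum of a low-rank and a sparse matrix. It has no incoherence condition and no bound on the size of either summand.

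**Proposition 11.** *Let $H=L+\Psi+N\in\mathbb R^{p\times p}$ and $k,s\ge1$. Suppose that $\mathrm{rank}(L)\le k$, that each row of $\Psi$ has at most $s$ nonzero entries, that $\|N\|_{\rm op}\le\delta$ and that $\|N\|_{\max}\le\lambda$. Given $(H,k,s,\lambda)$, a randomized algorithm with polynomial expected running time returns $\widehat H$ such that*
$$\|\widehat H-L-\Psi\|_F^2\lesssim k\delta^2\log p+k^6ps\lambda^2 .$$

*Proof.* See Appendix A.4.1.

**Theorem 12.** *Assume (i)–(iii) with $s\ge1$ and $n\ge Cp$. There is an estimator, using $K$ and $s$, that with high probability runs in polynomial time and satisfies*
$$\mathrm{KL}(\Sigma,\widehat\Sigma)\lesssim K^6\,\frac{ps\log p}n .$$

*Proof.* See Appendix A.4.2.

For bounded $K$ and $s\ge1$, Theorems 6 and 12 give the rate $ps\log p/n$ for all $n\gtrsim\log p$. This is the rate of thresholding when there are no factors (Bickel and Levina, 2008), and it is minimax for that problem under the growth conditions of Cai and Zhou (2012). We do not claim that the power of $K$ in Theorem 12 is sharp.

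## Appendix A. Main proofs

The auxiliary Lemmas 13 and 14 are stated in Appendix C. Since $\log p\le\ell+\log n$, the condition $n\ge CK\ell$ with $C$ large makes both $K/n$ and $\log p/n$ smaller than any prescribed constant. We use this without comment in union bounds.

### A.1. Proofs of Section 4

#### A.1.1. Proof of Proposition 3

Choose a $p\times k$ matrix whose column space contains that of $L$. Denote its rows by $\beta_i^\top$, and put $b_i=\beta_i/\sqrt{d_i}$. Call a split *good for $j$* if $j$ is redundant both in $I\cup\{j\}$ and in $J\cup\{j\}$. If $k=0$, every split is good.

*A good split gives an accurate estimate.* If $b_j=\sum_{i\in J}u_ib_i$ with $\|u\|_2\le1$, put $v=e_j-\sum_{i\in J}u_i\sqrt{d_j/d_i}\,e_i$. Define $w$ from $I$ in the same way. Then
$$v\in e_j+\mathbb R^J,\qquad w\in e_j+\mathbb R^I,\qquad Lv=Lw=0,\qquad |v|_{\Sigma_0}^2\vee|w|_{\Sigma_0}^2\le2d_j .$$
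The hypothesis on $S$ gives, for all $x$ and $y$,
$$|x^\top(S-\Sigma_0)y|\le\varepsilon|x|_{\Sigma_0}|y|_{\Sigma_0},\qquad \tfrac12|x|_{\Sigma_0}^2\le|x|_S^2\le\tfrac32|x|_{\Sigma_0}^2 .$$
In particular, $|v|_S^2\vee|w|_S^2\le3d_j$. For $y\in\mathbb R^I$ we have $y^\top\Sigma_0v=y^\top Dv=0$, so $|y^\top Sv|\le2\varepsilon\sqrt{d_j}\,|y|_S$. Hence $|\Pi_Iv|_S^2\le4\varepsilon^2d_j$, and the objective in (3.1) is at most $7d_j$ at $v$. It follows that
$$|\widehat v|_S^2\le7d_j,\qquad|\Pi_I\widehat v|_S^2\le7\varepsilon^2d_j .$$

Since $w-e_j\in\mathbb R^I$, we have $e_j-\Pi_Ie_j=w-\Pi_Iw$. The supports of $\widehat v$ and $w$ meet only at $j$, so $\widehat v^\top\Sigma_0w=\widehat v^\top Dw=d_j$. Therefore
$$|\widehat d-d_j|=|\widehat v^\top(S-\Sigma_0)w-(\Pi_I\widehat v)^\top Sw|\le(\sqrt{28}+\sqrt{21})\,\varepsilon d_j\le10\,\varepsilon d_j .$$

*Most splits are good.* We use the uniform sampling argument of Cohen et al. (2015). Let $G$ be a uniformly random subset of $[p]$. Both $I\cup\{j\}$ and $J\cup\{j\}$ are distributed as $G$ given $j\in G$. If $q_j$ is the probability that a split is not good for $j$, Lemma 2 gives
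$$\sum_jq_j\le4\sum_j\mathbb P\{j\in G\text{ and $j$ is not redundant in }G\}\le8k .$$
At most $32k$ indices have $q_j>1/4$. For any other index, Hoeffding's inequality shows that more than half of the $n$ splits are good, except with probability $e^{-n/8}$. The median is then accurate, and a union bound finishes the proof. ∎

#### A.1.2. Proof of Proposition 4

Write $\mathbf X=\mathbf ZA^\top+\mathbf W$, and let $\mathbf W_0=\mathbf W\,\mathrm{diag}(\sigma_j)^{-1}$. Choose $Q\in\mathbb R^{n\times(n-K)}$ with orthonormal columns, as a function of $\mathbf Z$, such that $Q^\top\mathbf Z=0$. The rows of $\mathbf W_0$ are independent Gaussian vectors whose covariance has spectrum in $[1/\rho,\rho]$. The same is true of $Q^\top\mathbf W_0$. Our assumption gives $r\ge2\sqrt K$ and $K\le n/2$.

Let $\mathcal C=\{u:\|u\|_1\le4r\|u\|_2\}$. With $h=16r^2$ and $c_0\le1/4$,
$$h\log(e+p/h)\le16c_0^2\{2+\log(1/16c_0^2)\}\,n .$$
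For $c_0$ small, Lemma 13(b) therefore shows that, with probability at least $1-Ce^{-cn}$,
$$\|Q^\top\mathbf W_0u\|_2\ge\gamma\sqrt n\,\|u\|_2,\qquad\|\mathbf W_0u\|_2\le\gamma^{-1}\sqrt n\,\|u\|_2\qquad\text{for all }u\in\mathcal C.\tag{A.1}$$
Put $\nu_j^2=1/(\Sigma^{-1})_{jj}$ and $v^{(j)}=\nu_j^2\Sigma^{-1}e_j$, so that $v^{(j)}_j=1$ and $|v^{(j)}|_\Sigma=\nu_j$. With probability at least $1-Ce^{-cn}$, we also have
$$\|\mathbf Xe_j\|_2^2\le2n\Sigma_{jj},\qquad\|\mathbf Xv^{(j)}\|_2^2\le2n\nu_j^2\qquad\text{for all }j.\tag{A.2}$$
We work on these two events. For any $v$, write $u=(\sigma_iv_i)_i$, and note that $\|\mathbf Xv\|_2\ge\|Q^\top\mathbf W_0u\|_2$.

(a) The claim holds initially, by (A.1) with $v=e_j$. Suppose that it holds at some stage, and that $\sigma_j>t_j/2$. Any $v$ that is feasible in (3.2) has $\|u\|_2\ge\sigma_j>t_j/2$ and $\|u\|_1\le rt_j\le2r\|u\|_2$. In the exhaustive variant, the omitted terms add at most $\sqrt{2K}\|u\|_2$. In both cases $u\in\mathcal C$, so $m_j(t)\ge\gamma\sigma_j>\gamma t_j/2$ and $t_j$ is not halved. This proves (a). Together with (A.2), it bounds the number of halvings. At termination,
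$$m_j(t)>\gamma t_j/2\qquad\text{for all }j.\tag{A.3}$$

(b) Suppose that $E$ contains a set $G$ of size $2K$. Apply Lemma 2 to the vectors $a_i/t_i$, $i\in G$. It gives $j\in G$ and $y\in\mathbb R^G$ with $y_j=1$, $\|y\|_2^2\le2$ and $\sum_iy_ia_i/t_i=0$. Put $v_i=t_jy_i/t_i$. Then $v_j=1$, $A^\top v=0$ and $\sum_it_i|v_i|\le2\sqrt K\,t_j\le rt_j$. The vector $u$ is $2K$-sparse, so it lies in $\mathcal C$, and $\|u\|_2\le\sqrt2c_1t_j$. By (A.1),
$$m_j(t)\le\sqrt2c_1t_j/\gamma<\gamma t_j/2,$$
which contradicts (A.3).

(c) We have $\nu_j^2\ge|v^{(j)}|_{\Sigma_W}^2\ge\sigma_j^2/\rho$, and $t_j^2\le2\Sigma_{jj}/\gamma^2$ by (A.2).

(d) Now $r\ge4K$. Put $v=v^{(j)}$ and $y=Tv$. Choose $i$ with $|y_i|=\|y\|_\infty$, so that $|y_i|\ge t_j$.

If $\|y\|_1\le r|y_i|$, then $v/v_i$ is feasible for $m_i(t)$. Hence (A.2) and (A.3) give $\sqrt2\nu_j\ge\gamma|y_i|/2\ge\gamma t_j/2$.

Otherwise $\|y_{E^c}\|_1\ge(r-2K)|y_i|\ge rt_j/2$, and
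$$\nu_j^2\ge\rho^{-1}\sum_l\sigma_l^2v_l^2\ge c_2\|y_{E^c}\|_2^2\ge\frac{c_2r^2t_j^2}{4p}.\tag{A.4}$$
In both cases $t_j^2/\nu_j^2\lesssim1+p\ell/n$.

For the exhaustive variant, either $\|y_{E^c}\|_1>rt_j$ and (A.4) applies, or $v$ is feasible for $m_j(t)$ with $E$ omitted and $\sqrt2\nu_j\ge\gamma t_j/2$. This argument does not use $r\ge4K$. ∎

### A.2. Proofs of Section 5

#### A.2.1. Proof of Theorem 5

Let $\delta=\sqrt{p/n}<1/14$. Fix an admissible $D$ whose sum $\mathcal E$ is within $\delta^2$ of the infimum. Write
$$I_p-\Sigma^{-1/2}D\Sigma^{-1/2}=M_1+M_2,$$
where $M_1$ carries the $k$ eigenvalues of modulus above $\delta$. Then $k\delta^2+\|M_2\|_F^2=\mathcal E$. Put
$$L=\Sigma^{1/2}M_1\Sigma^{1/2},\qquad\Sigma_0=D+L=\Sigma-\Sigma^{1/2}M_2\Sigma^{1/2}.$$

By Lemma 13(a), with probability at least $1-2e^{-p/2}$,
$$(1-5\delta)\Sigma\preceq S\preceq(1+5\delta)\Sigma.\tag{A.5}$$
Then $\overline\Sigma$ has its spectrum in $[1/2,2]$. Since $6\delta/(1-\delta)\le\varepsilon$, Proposition 3 applies to $\Sigma_0$. On its event, $D-\widehat D=D_1+D_2$ with $D_1$ and $D_2$ diagonal, $\mathrm{rank}(D_1)\le32k$ and $-10\varepsilon D\preceq D_2\preceq10\varepsilon D$.

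The matrix $L_1=\overline L+\overline{D_1}$ has rank at most $33k$, and
$$I_p-\overline{\widehat D}=L_1+\overline{D_2}+\overline{S-\Sigma_0}.$$
Because $D\preceq4S$ and $\Sigma_0\preceq2S$, the last two terms have operator norms at most $40\varepsilon$ and $2\varepsilon$. Lemma 14(a) gives $\|\widehat L-L_1\|_F^2\lesssim k\delta^2$.

Next, $\overline\Sigma-L_1-\overline{\Sigma-\Sigma_0}=\overline{D-D_1}$ lies in the range of $\mathcal P$. Consequently,
$$\widehat L+\mathcal P(\overline{S'}-\widehat L)-\overline\Sigma=\mathcal P(\overline{S'}-\overline\Sigma)+(\mathrm{id}-\mathcal P)(\widehat L-L_1-\overline{\Sigma-\Sigma_0}).$$
The squared Frobenius norm of the last term is at most $C(k\delta^2+\|M_2\|_F^2)=C\mathcal E$.

For the first term, condition on $S$. The range of $\mathcal P$ has dimension $p$. Apply Lemma 13(c), with $x=3p$, to a $1/2$-net of its unit sphere with at most $5^p$ points. This gives $\|\mathcal P(\overline{S'}-\overline\Sigma)\|_F\lesssim\delta$ with probability at least $1-2e^{-p}$.

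Finally, $\mathcal Q$ projects onto a convex set containing $\overline\Sigma$, so it does not increase the error. The loss is invariant under congruence, and Lemma 14(c) completes the proof. ∎

#### A.2.2. Proof of Theorem 6

Condition on $\mathbf X$, on the event of Proposition 4. The loss is unchanged when $X$ is replaced by $T^{-1}X$, so we use these coordinates and keep the same symbols. Then $\sigma_j\le1$ for all $j$, and $\sigma_j\ge c_1$ for $j\notin E$. Let $I_E$ be the diagonal indicator matrix of $E$, and put
$$L=AA^\top,\qquad\Psi_1=\Sigma_W+I_E,\qquad\Sigma_1=L+\Psi_1,\qquad\omega=K(1+p/n).$$
By (ii), $c_2I_p\preceq\Psi_1\preceq2\rho I_p$, so $\Psi_1$ is feasible in (3.3).

*The low-rank part.* Write $\widetilde{\mathbf X}=\mathbf M+\mathbf W$ with $\mathbf M=\mathbf ZA^\top$, where $\mathbf Z$ and $\mathbf W$ now belong to the second sample. By Lemma 13(a), with probability at least $1-Ce^{-cn}$,
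$$\|\mathbf W\|_{\rm op}\le\tau,\qquad\tfrac12I_K\preceq\mathbf Z^\top\mathbf Z/n\preceq2I_K.\tag{A.6}$$
Let $\mathbf R=\widehat{\mathbf M}-\mathbf M$. Lemma 14(a) gives
$$\mathrm{rank}(\widehat{\mathbf M})\le K,\qquad\mathrm{rank}(\mathbf R)\le2K,\qquad\|\mathbf R\|_{\rm op}\le2\tau.\tag{A.7}$$
Put $\widetilde L=\widehat{\mathbf M}^\top\widehat{\mathbf M}/n$ and $\Gamma=\mathbf R^\top\mathbf R/n$. Then
$$\mathrm{tr}\,\Gamma\lesssim\omega,\qquad L\preceq4\widetilde L+4\Gamma,\qquad\widetilde L\preceq4L+2\Gamma.\tag{A.8}$$

*The noise part.* Let $N=\mathbf W^\top\mathbf W/n-\Sigma_W$. Since $\widetilde{\mathbf X}-\widehat{\mathbf M}=\mathbf W-\mathbf R$, we have $S_{\rm res}=\Psi_1+N+F$, where
$$F=(\mathbf R^\top\mathbf R-\mathbf R^\top\mathbf W-\mathbf W^\top\mathbf R)/n-I_E,\qquad\|F\|_*\lesssim\omega .$$
By Lemma 13(c), $\|N\|_{\max}\le\lambda$ with high probability.

For the diagonal of $N$, consider $\{\sum_j(\|\mathbf We_j\|_2-\sigma_j\sqrt n)^2\}^{1/2}$. This is a 1-Lipschitz function of $\mathbf W$ with mean at most $\sqrt{2p}$. By Gaussian concentration, it is at most $\sqrt{2p}+\sqrt{\rho n}$ with high probability. Also $\max_j\|\mathbf We_j\|_2\le2\sqrt n$ with high probability. Together these bounds give $\sum_jN_{jj}^2\lesssim1+p/n$.

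Let $H=\widehat\Psi-\Psi_1$, so that $\|H\|_{\rm op}\le2\rho$. Compare the objective in (3.3) at $\widehat\Psi$ and at $\Psi_1$. Outside the support of $\Psi_1$, the penalty dominates $N_{ij}H_{ij}$. The support has at most $ps$ off-diagonal entries. Hence
$$\tfrac12\|H\|_F^2\le2\rho\|F\|_*+\Big\{\Big(\sum_jN_{jj}^2\Big)^{1/2}+2\lambda\sqrt{ps}\Big\}\|H\|_F .$$
By Lemma 14(c),
$$\mathrm{KL}(\Psi_1,\widehat\Psi)\lesssim\|H\|_F^2\lesssim\omega+ps\log p/n.\tag{A.9}$$

*The loss.* In our coordinates the estimator is $\widehat\Sigma=\widetilde L+\widehat\Psi$. We have $\widehat\Sigma\succeq\widehat\Psi\succeq c_2I_p$ and $\mathrm{tr}(\widehat\Sigma^{-1}\widetilde L)\le K$. Thus (A.8) gives
$$\mathrm{tr}(\widehat\Sigma^{-1}\Sigma)\le\mathrm{tr}(\widehat\Psi^{-1}\Psi_1)+C\omega .$$
Using (A.8), $\mathrm{rank}(L)\le K$ and $\Psi_1\preceq2\rho I_p$, we also get
$$\begin{aligned}\log\frac{\det\widehat\Sigma}{\det\widehat\Psi}&\le\log\det(I_p+\widetilde L/c_2)\le\log\det(I_p+4L/c_2)+2\,\mathrm{tr}\,\Gamma/c_2\\&\le\log\det\{I_p+L/(2\rho)\}+C\omega\le\log\frac{\det\Sigma_1}{\det\Psi_1}+C\omega .\end{aligned}$$
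Adding the two displays yields
$$2\,\mathrm{KL}(\Sigma,\widehat\Sigma)\le2\,\mathrm{KL}(\Psi_1,\widehat\Psi)+C\omega+\log\frac{\det\Sigma_1}{\det\Sigma}.$$

Since $\Sigma_1=\Sigma+I_E$, Hadamard's inequality bounds the last term by $\sum_{j\in E}\log\{1+(\Sigma^{-1})_{jj}\}$. By Proposition 4(b) and (c), this sum is at most $CK\log(e\kappa)$. When Proposition 4(d) applies, it is at most $CK\ell\lesssim\omega$. Combining these bounds with (A.9) proves the theorem. ∎

### A.3. Proofs of Section 6

#### A.3.1. Proof of Theorem 8

Both sides of the claim are invariant under changes of units, so we use the coordinates of Appendix A.2.2. The bounds (A.6) and (A.7) do not use (iii), and they show that $\widehat U$ has at most $K$ columns.

Let $P=\widehat U\widehat U^\top$. Since $\Sigma_W\preceq\rho I_p$, we have $\mathcal I(\widehat B)\succeq\rho^{-1}A^\top PA$. Moreover $\mathbf M(I_p-P)=-\mathbf R(I_p-P)$, which gives $\|A^\top(I_p-P)\|_{\rm op}^2\le8\tau^2/n$. Therefore
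$$A^\top PA\succeq A^\top A-\frac{8\tau^2}nI_K\succeq c_1^2\sum_{j\notin E}\frac{a_ja_j^\top}{\sigma_j^2}-C\Big(1+\frac pn\Big)I_K.\qquad∎$$

#### A.3.2. Proof of Corollary 9

On the event of Theorem 8, $\mathcal I=\mathcal I(\widehat B)\succeq c\bar\xi I_K$. Hence $\widehat B^\top A$ is an invertible $K\times K$ matrix, and $(\widehat B^\top A)^{-1}\widehat B^\top X$ equals $Z$ plus independent $N_K(0,\mathcal I^{-1})$ noise. The projected classes have Mahalanobis distance $\Delta_B$ with $\Delta^2/(1+C/\bar\xi)\le\Delta_B^2\le\Delta^2$. Their Bayes risk is thus $R_z^*+O(1/\bar\xi)$.

Fisher's rule is affine equivariant, so we may take the projected classes to be $N_K(\pm\mu,I_K)$ with $\|\mu\|_2=\Delta_B/2$. The sample means and the pooled covariance have errors $O_{\mathbb P}(\sqrt{K/n})$, in Euclidean and operator norm respectively. The angle $\theta$ between the fitted direction and $\mu$ has the same order, as does the distance $b$ from the fitted hyperplane to the origin. The misclassification probability is
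$$\tfrac12\Phi(b-\|\mu\|_2\cos\theta)+\tfrac12\Phi(-b-\|\mu\|_2\cos\theta)=\Phi(-\|\mu\|_2)+O(\theta^2+b^2).\qquad∎$$

#### A.3.3. Proof of Corollary 10

Let $f_y$ and $\widehat f_y$ be the true and fitted densities. Wherever $\widehat g$ differs from the Bayes rule, $|f_1-f_0|\le\sum_y|f_y-\widehat f_y|$. The excess risk is therefore at most $\frac12\sum_y\|f_y-\widehat f_y\|_1$. By the triangle and Pinsker inequalities,
$$\|f_y-\widehat f_y\|_1\lesssim\|\Sigma_y^{-1/2}(\widehat\mu_y-\mu_y)\|_2+\mathrm{KL}(\Sigma_y,\widehat\Sigma_y)^{1/2}.$$
Apply Lemma 13(a) to the first term and Theorem 5 to the second. ∎

### A.4. Proofs of Section 7

#### A.4.1. Proof of Proposition 11

The argument combines the sampling and peeling scheme of Chierichetti et al. (2017) with the constraint sampling argument of Clarkson (1995). Subscripts select rows. Put
$$\eta=(1+2\sqrt k)\lambda,\qquad s'=(4k+1)s,\qquad q=17ks'.$$
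We maintain a set $\mathcal R$ of untreated rows, initially $[p]$. If $|\mathcal R|\le8k$, we return $H_{\mathcal R}$ for these rows, with squared error at most $8k\delta^2$. Otherwise we find and treat a block of rows as follows.

*Finding a block.* Draw $J\subset\mathcal R$ uniformly among sets of size $4k$. For each $i\in\mathcal R\setminus J$, draw $m=\lfloor p/(2s')\rfloor$ columns independently and uniformly. Let $u_i$ be the vector of smallest Euclidean norm, if one exists, such that $H_i-u_i^\top H_J$ is bounded by $\eta$ in modulus on these columns. Call $i$ a *success* if this residual has at most $q$ entries of modulus above $\eta$ among all $p$ columns.

We claim that a uniformly chosen $i$ succeeds with probability at least $1/8$. If $m=0$, then $q\ge p$ and there is nothing to prove. Otherwise, apply Lemma 2 to the rows of $L$ in $J\cup\{i\}$. By exchangeability, with probability at least $1/2$ we have $L_i=u^\top L_J$ for some $u$ with $\|u\|_1\le2\sqrt k$.

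Suppose that this happens. Call a column *clean* if $\Psi$ vanishes there on all rows in $J\cup\{i\}$. At most $s'$ columns are not clean, and $u$ satisfies the constraint of every clean column. With probability at least $1/2$, all sampled columns are clean. Given this event, they are independent and uniform on the clean columns.

By the optimality conditions and Carathéodory's theorem for cones, the solution of a feasible minimum-norm problem in $\mathbb R^{4k}$ is determined by at most $4k$ of its linear constraints. So among $m+1$ clean constraints, at most $4k$ can be violated by the solution for the other $m$. By exchangeability, the expected number of clean columns violated by $u_i$ is at most $4kp/(m+1)\le8ks'$. With probability at least $1/2$ there are at most $16ks'$ of them, and then $i$ succeeds. This proves the claim.

It follows that, with probability at least $1/16$, at least $1/16$ of the rows in $\mathcal R\setminus J$ succeed. Repeat the draw until this happens. Let $G$ be the set of successes, and let $U$ have rows $u_i^\top$, $i\in G$. Then $|G|\ge|\mathcal R|/32$.

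*The residual is flat outside a few columns.* Put $M=L_G-UH_J$ and
$$H'=H_G-UH_J=M+\Psi_G+N_G .$$
The matrix $M$ has rank at most $5k$, and each of its rows has at most $q+s$ entries of modulus above $2\eta$.

For the analysis only, select $q+s+1$ disjoint sets of columns of $M$ in succession. Each set is a basis of maximum volume among the columns that remain, and is empty if no nonzero column remains. By Cramer's rule, any unselected column is a combination of each of these bases with coefficients in $[-1,1]$. For a given row, one of the bases avoids all of its large entries. Hence every entry in an unselected column has modulus at most $10k\eta$.

Let $M_1$ be $M$ with the selected columns set to zero. Then
$$H'=M_1+\Psi'+N_G,\qquad\mathrm{rank}(M_1)\le5k,\qquad\|M_1+N_G\|_{\max}\le11k\eta,$$
where $\Psi'=M-M_1+\Psi_G$ has at most $Ck^3s$ nonzero entries per row.

*Treating the block.* Let $\widetilde\Psi$ keep the entries of $H'$ of modulus above $11k\eta$. It vanishes outside the support of $\Psi'$, and $\|\widetilde\Psi-\Psi'\|_{\max}\le22k\eta$. Thus $\|\widetilde\Psi-\Psi'\|_F^2\lesssim|G|k^6s\lambda^2$. Return
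$$\widehat H_G=UH_J+\widetilde\Psi+[H'-\widetilde\Psi]_{5k},$$
and remove $G$ from $\mathcal R$. Since $L_G+\Psi_G=UH_J+\Psi'+M_1$, Lemma 14(b) bounds the squared error on this block by $C(k\delta^2+|G|k^6s\lambda^2)$. There are $O(\log p)$ disjoint blocks, and summing over them proves the proposition. ∎

#### A.4.2. Proof of Theorem 12

Compute $T$ from $\mathbf X$, and use the coordinates of Appendix A.2.2. In this proof, let $S=\widetilde{\mathbf X}^\top\widetilde{\mathbf X}/n$ and $\overline M=S^{-1/2}MS^{-1/2}$. Then
$$S=L_n+\Sigma_W+N,\qquad L_n=(A\mathbf Z^\top\widetilde{\mathbf X}+\mathbf W^\top\mathbf ZA^\top)/n,$$
where $\mathrm{rank}(L_n)\le2K$ and $N=\mathbf W^\top\mathbf W/n-\Sigma_W$. By Lemma 13, with high probability, (A.5) holds, $\|N\|_{\rm op}\lesssim\sqrt{p/n}$ and $\|N\|_{\max}\le\lambda=C_0\sqrt{\log p/n}$.

Apply Proposition 11 to $(S,2K,s+1,\lambda)$. Markov's inequality bounds its running time by a polynomial, except with probability $1/p$. The error $F_0=L_n+\Sigma_W-\widehat H$ satisfies $\|F_0\|_F^2\lesssim K^6ps\log p/n$. Our estimator, in the rescaled coordinates, is
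$$\widehat\Sigma=S^{1/2}\,\mathcal Q\big\{\overline{\widehat H}+[I_p-\overline{\widehat H}]_{7K}\big\}\,S^{1/2}.$$

Since $S\succeq\Sigma_W/2$, Proposition 4(b) shows that at most $2K$ eigenvalues of $S$ lie below $c_2/2$. Hence $S^{-1/2}=B_1+B_2$ with $\mathrm{rank}(B_1)\le2K$ and $\|B_2\|_{\rm op}\le C$. From $\Sigma-\widehat H=(AA^\top-L_n)+F_0$ we obtain
$$\overline\Sigma-\overline{\widehat H}=M+B_2F_0B_2,\qquad\mathrm{rank}(M)\le3K+4K .$$
Therefore
$$I_p-\overline{\widehat H}=M+B_2F_0B_2+(I_p-\overline\Sigma),\qquad\|I_p-\overline\Sigma\|_{\rm op}\lesssim\sqrt{p/n}.$$
By Lemma 14(b), the argument of $\mathcal Q$ is within squared Frobenius distance $C(\|F_0\|_F^2+pK/n)$ of $\overline\Sigma$. We conclude as in Appendix A.2.1. ∎

## Appendix B. Proof of the minimax lower bounds

Let $q=p-K\ge p/2$. For $\Theta\in\mathbb R^{q\times K}$, let $P_\Theta$ be the law of $(Z,\Theta Z+W')$, where $Z$ and $W'$ are independent standard Gaussian vectors. Its covariance matrix is positive definite, and is the limit of elements of $\mathcal F(K)$ obtained by adding vanishing noise to the first block. The probabilities in Theorem 1 are lower semicontinuous in the covariance matrices, by Fatou's lemma. It therefore suffices to prove the bounds for this family.

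Give the entries of $\Theta$ independent $N(0,\tau^2)$ priors. Given $n$ observations, the rows of $\Theta$ are independent Gaussian vectors with common covariance $V=(\mathbf Z^\top\mathbf Z+\tau^{-2}I_K)^{-1}$. Let $\widetilde\Theta$ be the posterior mean.

*Part 1.* Take $\tau^2=1/n$. By Lemma 13(a), $\|\mathbf Z\|_{\rm op}\le4\sqrt n$ with probability at least $1/2$, and then $\mathrm{tr}\,V\ge K/(17n)$.

An estimate $\widehat\Sigma\succ0$ assigns a conditional law $N_q(\widehat\Theta z,\Lambda)$ to the second block given the first. By the chain rule,
$$2\,\mathrm{KL}(\Sigma,\widehat\Sigma)\ge\mathrm{tr}\,\Lambda^{-1}-q+\log\det\Lambda+\|\Lambda^{-1/2}(\widehat\Theta-\Theta)\|_F^2 .$$
Given the data, the last term is the squared norm of a Gaussian vector. Its mean is at least $\mathrm{tr}(\Lambda^{-1})\,\mathrm{tr}\,V$, and its second moment is at most three times its squared mean. By the Paley–Zygmund inequality, it exceeds half its mean with probability at least $1/12$. Thus, with probability at least $1/24$,
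$$2\,\mathrm{KL}(\Sigma,\widehat\Sigma)\ge\Big(1+\frac K{34n}\Big)\mathrm{tr}\,\Lambda^{-1}-q+\log\det\Lambda\ge q\log\Big(1+\frac K{34n}\Big)\gtrsim\frac{pK}n .$$

*Part 2.* Let the classes have laws $P_0$ and $P_\Theta$. For a small constant $b\le1$, put
$$\tau^2=b\min\{1/n,1/(qK)\},\qquad\epsilon^2=qK\tau^2\le1 .$$
The total variation distance between the classes is $d_\Theta=\mathbb E_Z\{2\Phi(\|\Theta Z\|_2/2)-1\}$. Under the prior, $\|\Theta Z\|_2$ is $\tau$ times a product of independent $\chi_q$ and $\chi_K$ variables. Hence $\mathbb E d_\Theta\ge c'\epsilon$ and $\mathbb E d_\Theta^2\le\epsilon^2$, with $c'>0$ independent of $b$. The excess risk is
$$\mathcal E=\tfrac12\big[d_\Theta-(P_\Theta-P_0)\{\widehat g=1\}\big]\in[0,d_\Theta].$$

Let $\widetilde P$ be the posterior predictive law of class 1. Its second block, given the first block $z$, has law $N_q(\widetilde\Theta z,(1+z^\top Vz)I_q)$. Moreover $V\preceq\tau^2I_K$, and
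$$\mathbb E\|\widetilde\Theta\|_F^2=q\,\mathbb E\,\mathrm{tr}(\tau^2I_K-V)\le qKn\tau^4 .$$
Since $x-\log(1+x)\le x^2/2$ for $x\ge0$, the expected Kullback–Leibler divergence of $\widetilde P$ from $P_0$ is at most
$$\tfrac12qKn\tau^4+\tfrac34qK^2\tau^4\le2b\epsilon^2 .$$
Conditioning on the data and applying Pinsker's inequality gives $\mathbb E\,(P_\Theta-P_0)\{\widehat g=1\}\le\sqrt b\,\epsilon$. For $\sqrt b\le c'/2$, we obtain $\mathbb E\mathcal E\ge c'\epsilon/4$ and $\mathbb E\mathcal E^2\le\epsilon^2$. The Paley–Zygmund inequality completes the proof. ∎

## Appendix C. Auxiliary lemmas

The first lemma collects standard results; see Vershynin (2018) and, for the deviation inequality in (b), Liaw et al. (2017).

**Lemma 13.** *Let $\mathbf G$ be an $m\times d$ standard Gaussian matrix, and let $x>0$.*

*(a) With probability at least $1-2e^{-x^2/2}$, every unit vector $y$ satisfies*
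$$\big|\|\mathbf Gy\|_2-\sqrt m\big|\le\sqrt d+x.$$

*(b) For a bounded symmetric set $\mathcal T\subset\mathbb R^d$, let $w(\mathcal T)=\mathbb E\sup_{y\in\mathcal T}g^\top y$, with $g$ standard Gaussian. With probability at least $1-2e^{-x^2}$,*
$$\sup_{y\in\mathcal T}\big|\|\mathbf Gy\|_2-\sqrt m\,\|y\|_2\big|\le C\Big\{w(\mathcal T)+x\sup_{y\in\mathcal T}\|y\|_2\Big\}.$$
*For $h\ge1$ and $M\in\mathbb R^{d\times d}$, the set $\mathcal T=\{Mu:\|u\|_2\le1,\ \|u\|_1\le\sqrt h\}$ has $w(\mathcal T)\le C\|M\|_{\rm op}\sqrt{h\log(e+d/h)}$.*

*(c) Let $S$ be the sample second moment matrix of $m$ independent $N_d(0,V)$ vectors, and let $M$ be a fixed symmetric matrix. With probability at least $1-2e^{-x}$,*
$$|\mathrm{tr}\{M(S-V)\}|\le C\|V\|_{\rm op}\|M\|_F\big(\sqrt{x/m}+x/m\big).$$

**Lemma 14.** *In (a) and (b), let $\mathrm{rank}(M)\le k$.*

*(a) If $\|N\|_{\rm op}\le\tau$, then $\mathsf T_\tau(M+N)$ has rank at most $k$ and is within $2\tau$ of $M$ in operator norm.*

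*(b) For all $F$ and $N$, we have $\|[M+F+N]_k-M\|_F\le2\|F\|_F+2\sqrt{2k}\,\|N\|_{\rm op}$.*

*(c) If $V$ and $V'$ are symmetric with spectra in $[a,b]\subset(0,\infty)$, then $\mathrm{KL}(V,V')\le C(a,b)\|V-V'\|_F^2$.*

*Proof.* Part (a) follows from Weyl's inequality and the triangle inequality.

For (b), the difference $H=[M+F+N]_k-M$ has rank at most $2k$. Optimality of the truncation gives
$$\|H\|_F^2\le2\,\mathrm{tr}\{H^\top(F+N)\}\le2\|H\|_F\big(\|F\|_F+\sqrt{2k}\,\|N\|_{\rm op}\big).$$

For (c), the eigenvalues $x_i$ of $V'^{-1/2}VV'^{-1/2}$ lie in $[a/b,b/a]$. On this interval, $x-1-\log x\le C(a,b)(x-1)^2$. Finally, $\sum_i(x_i-1)^2\le a^{-2}\|V-V'\|_F^2$. ∎
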